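\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Hyp}{\mathcal{C}_2\wr\mathcal{S}_m}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Galois groups of random reciprocal polynomials]{Galois groups of random reciprocal polynomials of large degree: the optimal exponent}
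\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a monic reciprocal polynomial $A\in\Z[T]$ of degree $2m$ whose $m$ free coefficients are drawn independently from a law of finite, positive variance. We show that $A$ is reducible with probability $O(m^{-1/2})$, and that its Galois group is the full hyperoctahedral group $\Hyp$ outside an event of probability $O(m^{-1/2}(\log m)^{11})$. The exponent $1/2$ is optimal in both statements. The results are unconditional and extend to coefficients with different laws. Hokken and Koukoulopoulos had shown, under a Fourier-analytic hypothesis, that the Galois group is one of three groups with probability $1-O(m^{-c})$.

The main new ingredient is an interpolation argument that limits the number of multiple roots of $A$ modulo all large primes at once. It allows us to look for a simply ramified prime up to size $\exp(m^{1/2-o(1)})$.
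\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A random integer polynomial is expected to have the largest Galois group that its shape permits. A finer problem, going back to van der Waerden, is to determine how often this fails. For monic polynomials of fixed degree with coefficients in $[-H,H]$, Bhargava \cite{Bhargava} showed that the failure probability is $O(1/H)$.

Less is known when the law of the coefficients is fixed and the degree $n$ grows. After early work of Konyagin \cite{Kon99}, irreducibility with high probability was proved by Bary-Soroker and Kozma \cite{BK} for special laws, by Breuillard and Varj\'u \cite{BV} under the Riemann hypothesis for Dedekind zeta functions, and by Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} under a Fourier-analytic condition. These papers also show that the Galois group usually contains $\mathcal{A}_n$. Kogler \cite{Kogler} recently proved irreducibility unconditionally for coefficients in $\{0,1\}$. Blachar, Breuillard and Kozma \cite{BBK} showed that the discriminant is a square with probability $O(1/\log n)$ when the law has R\'enyi entropy greater than $12$.

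This paper concerns the reciprocal polynomial
\begin{equation}\label{eq:A}
A(T)=T^{2m}+1+a_0T^m+\sum_{j=1}^{m-1}a_j\big(T^{m-j}+T^{m+j}\big),
\end{equation}
where $a_0,\dots,a_{m-1}$ are independent random integers with laws $\mu_0,\dots,\mu_{m-1}$. If $A$ is squarefree, its Galois group $\CG_A$ permutes the pairs $\{z,z^{-1}\}$ of zeros, and so lies in the hyperoctahedral group $\Hyp$. If $A$ is not squarefree, we count it as having $\CG_A\neq\Hyp$.

Hokken and Koukoulopoulos \cite{HK} treated laws supported in $[-H,H]$, with $H\ll m^{1/2-\alpha}$, whose Fourier transforms are suitably small modulo four primes. An example is the uniform law on $35$ or more consecutive integers. Their main theorem says that, with probability $1-O(m^{-c})$ for some $c>0$, the polynomial $A$ is irreducible and $\CG_A$ is either $\Hyp$ or one of two specified subgroups of index $2$. We remove the Fourier condition, exclude the two subgroups, and find the best possible exponent.

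\begin{introtheorem}\label{thm:fixed}
Let $\mu$ be a probability measure on $\Z$ with finite, positive variance, and let $\mu_j=\mu$ for all $j$. Then, for $m\ge2$,
\[
\PP(A\textup{ is reducible})\ll_\mu\frac1{\sqrt m}
\qquad\text{and}\qquad
\PP(\CG_A\ne\Hyp)\ll_\mu\frac{(\log m)^{11}}{\sqrt m}.
\]
If $\mu$ is not supported on a single residue class modulo any prime, then both probabilities are $\gg_\mu m^{-1/2}$ for large $m$.
\end{introtheorem}

Thus, for coefficients in $\{0,1\}$, the Galois group fails to be maximal with probability $m^{-1/2+o(1)}$. Some logarithmic factor is needed in general. For coefficients $\pm1$ and $m\equiv0,3\bmod4$, the discriminant of $A$ is a nonzero square with probability of order $(\log m)/\sqrt m$, by work of Hokken \cite{Hokken}. Anderson, Bertelli and O'Dorney \cite{ABO} found a similar logarithm for reciprocal polynomials of fixed degree and large height.

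Theorem~\ref{thm:fixed} follows from two results in which the laws may depend on $j$ and on $m$. Write $\norm A_2$ for the Euclidean norm of the coefficient vector of $A$, and $\norm\mu_\infty$ for the largest mass that $\mu$ gives to a point.

\begin{introtheorem}\label{thm:irr}
Let $\alpha,\epsilon\in(0,1/2]$, and suppose that $\norm{\mu_j}_\infty\le1-\epsilon$ for all $j$. Then
\[
\PP\big(A\textup{ is reducible and }\norm A_2\le m^{1-\alpha}\big)\ll_{\alpha,\epsilon}m^{-1/2}.
\]
Moreover, the probability that $\norm A_2\le m^{1-\alpha}$ and that $A$ has more than one noncyclotomic irreducible factor, counted with multiplicity, is $\ll_{\alpha,\epsilon}\exp(-cm/(\log m)^4)$ for some $c=c(\epsilon)>0$.
\end{introtheorem}

The hypotheses of the main theorem of \cite{HK} imply that $\norm{\mu_j}_\infty\le1/\sqrt2$, and that $\norm A_2\le m^{1-\alpha/2}$ for large $m$. So Theorem~\ref{thm:irr} contains its irreducibility statement. For the Galois group we ask that each law overlap with a short translate of itself.

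\begin{definition}
A probability measure $\mu$ on $\Z$ is \emph{$\epsilon$-spread} if there is an integer $d\in[1,1/\epsilon]$ such that $\sum_{a\in\Z}\min\{\mu(a),\mu(a+d)\}\ge\epsilon$.
\end{definition}

Every law other than a point mass is $\epsilon$-spread for some $\epsilon$. The uniform law on any set of two or more consecutive integers is $\frac12$-spread. An $\epsilon$-spread measure has $\mu(b)\le1-\epsilon$ for every $b$: bound the minimum by $\mu(a+d)$ when $a\in\{b,b+d,b+2d,\dots\}$, and by $\mu(a)$ otherwise.

\begin{introtheorem}\label{thm:galois}
Let $\alpha,\epsilon\in(0,1/2]$, and suppose that every $\mu_j$ is $\epsilon$-spread. Then, for $m\ge2$,
\[
\PP\big(\CG_A\ne\Hyp\textup{ and }\norm A_2\le m^{1-\alpha}\big)\ll_{\alpha,\epsilon}\frac{(\log m)^{11}}{\sqrt m}.
\]
\end{introtheorem}

\begin{remark}
These results fall short of a complete answer in three ways. We expect that $(\log m)^{11}$ can be replaced by $\log m$, but we do not prove this. We do not remove the restriction on $\norm A_2$. Finally, \cite{HK} allows certain laws whose atoms move apart as $m$ grows; these are covered by Theorem~\ref{thm:irr} but not by Theorem~\ref{thm:galois}.
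\end{remark}

\subsection*{Notation}
We write $\ell=\log m$ and assume that $m$ is large in terms of $\alpha$ and $\epsilon$. Implied constants, and positive constants $c$, may depend on these two parameters. We put $e(x)=e^{2\pi ix}$ and $\hat\mu(x)=\sum_a\mu(a)e(ax)$, and $\norm x$ is the distance from $x$ to $\Z$. The $k$-th cyclotomic polynomial is $\Phi_k$. The Mahler measure of a polynomial $F$ is $M(F)$, and $M(z)$ is that of the minimal polynomial of an algebraic integer $z$. We use Landau's inequality $M(F)\le\norm F_2$, and Mahler's bound $|\Delta(F)|\le n^nM(F)^{2n-2}$ for the discriminant in degree $n$ \cite{Mahler}.

Two probabilistic inequalities recur. By the Kolmogorov--Rogozin inequality \cite{Rogozin}, a sum of $n$ independent random integers, each with atoms of mass at most $1-\epsilon$, has atoms of mass $\ll(\epsilon n)^{-1/2}$. By Hoeffding's inequality, independent uniform signs $\omega_i$ satisfy $\PP(|\sum\omega_ix_i|\ge u)\le2\exp(-u^2/(2\sum x_i^2))$.

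\section{Overview and proof strategy}\label{sec:overview}

Everywhere except in \S\ref{sec:deduction}, we assume that
\begin{equation}\label{eq:standing}
\operatorname{supp}\mu_j\subset[-m,m]\quad\text{and}\quad\norm{\mu_j}_\infty\le1-\epsilon\qquad(0\le j<m).
\end{equation}
For $j\in\Z$, define $C_j\in\Z[t]$ by $C_j(T+T^{-1})=T^j+T^{-j}$. As in \cite{HK}, we work with the \emph{trace polynomial}
\[
B(t)=a_0+\sum_{j=1}^{m-1}a_jC_j(t)+C_m(t),
\]
for which $A(T)=T^mB(T+T^{-1})$. When $A$ is squarefree, $\CG_B$ is the image of $\CG_A$ in $\mathcal S_m$. We also recall the classical identity
\begin{equation}\label{eq:disc}
\Delta(A)=B(2)B(-2)\Delta(B)^2.
\end{equation}

\subsection*{Factors and subfields}
If $A$ is reducible and $\norm A_2\le m^{1-\alpha}$, then one of its factors has Mahler measure at most $m^{(1-\alpha)/2}$. We show that there are so few polynomials of this kind that a union bound applies.

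\begin{proposition}[Polynomials of small Mahler measure]\label{prop:count}
Let $L$ be a number field of degree $r\le\ell^{10}$, and let $n\in[m/\ell^{10},2m]$ be an integer. There are at most $\exp(rn/\ell^{1/4})$ monic $Q\in\CO_L[T]$ of degree at most $n$ with
\[
\prod_{\sigma\colon L\to\mathbf C}M(Q^\sigma)\le m^{r(1-\alpha)/2}.
\]
\end{proposition}

The problem of counting integer polynomials of small Mahler measure was studied by Dubickas and Konyagin \cite{DK}. Our proof, in \S\ref{sec:count}, counts lattice points by a Gaussian sum. This device is borrowed from the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, although only an elementary triangular case is needed. In \S\ref{sec:factors} we draw two consequences.

\begin{proposition}[Factors of small Mahler measure]\label{prop:factors}\
\begin{enumerate}
\item[(a)] Let $F$ be either $B$ or $B-C_m$. With probability $1-O(\exp(-cm/\ell^4))$, every nonzero algebraic integer $z$ of degree at most $2m$ with $M(z)\le m^{(1-\alpha)/2}$ and $F(z+z^{-1})=0$ is a root of unity of order at most $m/4$.
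\item[(b)] We have $\sum_{k\le m/4}k\,\PP(\Phi_k\mid A)\ll m^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Subfields of small degree]\label{prop:subfields}
The probability that $A$ is irreducible, that $\norm A_2\le m^{1-\alpha}$, and that $\Q[T]/(A)$ has a subfield of degree in $[2,\ell^{10}]$, is $\ll e^{-cm}$.
\end{proposition}

\subsection*{Primitivity}
Proposition~\ref{prop:subfields} rules out very large blocks of imprimitivity for $\CG_B$. The remaining blocks are ruled out by one Frobenius element. We find it in \S\ref{sec:anatomy}, using the Fourier analysis of \S\ref{sec:fourier}.

\begin{proposition}[Long cycles]\label{prop:cycles}
Suppose that every $\mu_j$ is $\epsilon$-spread. Outside an event of probability $O(1/m)$, if $A$ is irreducible then $\CG_B$ contains an element with exactly one fixed point, all of whose other cycles are longer than $m/\ell^{10}$.
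\end{proposition}

\subsection*{Ramification}
Next we look for a prime dividing $\Delta(B)$ exactly once. Following Blachar, Breuillard and Kozma \cite{BBK}, we search among the primes $p$ for which $B$ has a double root in $\F_p$. The obstacle, identified in their paper, is that $B$ might have a further repeated factor $U$ modulo $p$. Equidistribution cannot exclude this once $p^{\deg U}$ exceeds the number of possible polynomials. They get around it by comparing with the size of the discriminant, which is why they need large entropy. We exclude such factors directly.

\begin{proposition}[Multiple roots]\label{prop:multiple}
With probability $1-O(1/m)$, for every prime $p>2m$ the greatest common divisor of $B$ and $B'$ in $\F_p[t]$ has degree at most $4\sqrt m\,\ell^3$.
\end{proposition}

The proof is in \S\ref{sec:interpolation}. We show that if there are many multiple roots, then the low-degree part of $B$ solves a differential equation determined by the rest of $B$. The idea of interpolating a differential equation comes from the list decoding algorithms of Kopparty \cite{Kopparty} and of Guruswami and Wang \cite{GW}. To treat all primes at once we use elimination, in the spirit of Ekedahl's sieve \cite{Ekedahl}.

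A permutation of the zeros of $A$ of the form $(z\;w)(z^{-1}\;w^{-1})$, with $w\ne z^{\pm1}$, will be called a \emph{reflection}. The last two propositions are proved in \S\S\ref{sec:ramification}--\ref{sec:disc}.

\begin{proposition}[Reflections]\label{prop:reflection}
Suppose that every $\mu_j$ is $\epsilon$-spread. Outside an event of probability $O(\ell^{11}/\sqrt m)$, if $A$ is squarefree then $\CG_A$ contains a reflection.
\end{proposition}

\begin{proposition}[The discriminant]\label{prop:disc}
Suppose that every $\mu_j$ is $\epsilon$-spread. Then $\Delta(A)$ is a nonzero square with probability $\ll\ell^{5/2}/\sqrt m$.
\end{proposition}

\section{From Propositions~\ref{prop:count}--\ref{prop:disc} to Theorems~\ref{thm:fixed}--\ref{thm:galois}}\label{sec:deduction}

We first reduce Theorems~\ref{thm:irr} and~\ref{thm:galois} to the case \eqref{eq:standing}. In Theorem~\ref{thm:galois}, let $d_j$ be the shift witnessing that $\mu_j$ is $\epsilon$-spread; in Theorem~\ref{thm:irr}, let $d_j=1$. Whenever $|a_j|>m$, replace $a_j$ by an independent uniform element of $\{0,d_j\}$. This does not change $A$ when $\norm A_2\le m^{1-\alpha}$. If $w=\PP(|a_j|>m)$, the new law has atoms of mass at most $\min\{1-\epsilon+w/2,\,1-w/2\}\le1-\epsilon/2$. In the spread case, its overlap with its translate by $d_j$ is at least $\max\{\epsilon-2w,\,w/2\}\ge\epsilon/5$. So we may assume \eqref{eq:standing}, after dividing $\epsilon$ by $5$.

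\subsection*{Proof of Theorem~\ref{thm:irr}}
If $\norm A_2\le m^{1-\alpha}$, then at most one irreducible factor of $A$, counted with multiplicity, has Mahler measure greater than $m^{(1-\alpha)/2}$. Outside the exceptional event of Proposition~\ref{prop:factors}(a), each of the others is $\Phi_k$ for some $k\le m/4$. This gives the second assertion, and Proposition~\ref{prop:factors}(b) then gives the first.\qed

\subsection*{Proof of Theorem~\ref{thm:galois}}
By Theorem~\ref{thm:irr} and Propositions~\ref{prop:subfields}, \ref{prop:cycles}, \ref{prop:reflection} and~\ref{prop:disc}, it is enough to show that $\CG_A=\Hyp$ whenever the following hold:
\begin{enumerate}
\item $A$ is irreducible, and $\Q[T]/(A)$ has no subfield of degree in $[2,\ell^{10}]$;
\item some $g\in\CG_B$ has one fixed point, and its other cycles are longer than $m/\ell^{10}$;
\item $\CG_A$ contains a reflection;
\item $\Delta(A)$ is not a square.
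\end{enumerate}
Suppose that $\CG_B$ has blocks of size $b$, with $1<b<m$. The block containing the fixed point of $g$ is a union of cycles of $g$, so $b>m/\ell^{10}$. The blocks then give a subfield of degree $m/b<\ell^{10}$, contrary to (1). Hence $\CG_B$ is primitive.

Let $\mathcal N$ be the normal subgroup of $\CG_A$ generated by its reflections. Its image in $\CG_B$ is nontrivial and normal, hence transitive. So each orbit of $\mathcal N$ on the zeros of $A$ meets every pair $\{z,z^{-1}\}$, and there are at most two orbits. Two orbits would be blocks for $\CG_A$ and would give a quadratic subfield. Hence $\mathcal N$ is transitive.

Form a graph on the $m$ pairs, with one edge for each reflection in $\CG_A$. It is connected. Working along a spanning tree, choose a zero $z_i$ from each pair so that the reflections in the tree preserve $\{z_1,\dots,z_m\}$. They generate the symmetric group of this set. By transitivity, some reflection in $\CG_A$ does not preserve the set, and it has the form $(z_i\;z_j^{-1})(z_i^{-1}\;z_j)$. Its product with $(z_i\;z_j)(z_i^{-1}\;z_j^{-1})$ is $(z_i\;z_i^{-1})(z_j\;z_j^{-1})$. It follows that $\CG_A$ contains $(\Hyp)\cap\mathcal A_{2m}$, which has index $2$. By (4), $\CG_A$ also contains an odd permutation.\qed

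\subsection*{Proof of Theorem~\ref{thm:fixed}}
Since $\EE\norm A_2^2\ll_\mu m$, we have $\PP(\norm A_2>m^{3/4})\ll_\mu m^{-1/2}$. The upper bounds follow from Theorems~\ref{thm:irr} and~\ref{thm:galois} with $\alpha=1/4$.

For the lower bound, note that $A(-1)=0$ if $a_0/2+\sum_{j=1}^{m-1}(-1)^ja_j+(-1)^m=0$. By hypothesis $\mu$ has an even atom. Condition on $a_0$ being equal to it and, if $m$ is even, on $a_{m-1}$ being equal to it too. The differences $a_{2i}-a_{2i-1}$ are independent and identically distributed, with mean zero, finite variance and span $1$. By the local limit theorem, their sum takes the required bounded value with probability $\gg_\mu m^{-1/2}$.\qed

\section{Counting polynomials of small Mahler measure}\label{sec:count}

We cover the polynomials to be counted by a small number of ellipsoids, and then count the lattice points in each. Integrals are over $\R/\Z$ unless indicated otherwise.

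\begin{lemma}\label{lem:majorant}
Let $2\le\lambda\le n/2$. There is a set $\mathcal V$ of at most $\exp(O(n\lambda^{-1}\log\lambda))$ bounded functions $\R/\Z\to\R$ of mean zero with the following property. For each monic $Q\in\mathbf C[T]$ of degree at most $n$, some $v\in\mathcal V$ satisfies
\[
\log|Q(e(y))|\le\log M(Q)+v(y)+O(\lambda)\qquad\text{for all }y.
\]
\end{lemma}

\begin{proof}
On the unit circle, $|Q(z)|=M(Q)\prod_i|1-\beta_iz|$ for at most $n$ numbers $\beta_i$ with $|\beta_i|\le1$. Put $\rho=1-\lambda/n$. If $|w|\le1$, then $|1-\rho w|\ge\rho|1-w|$, because $1-\rho w=\rho(1-w)+1-\rho$ and $\operatorname{Re}(1-w)\ge0$. Hence
\[
\log|Q(e(y))|\le\log M(Q)+2\lambda+u(y),\qquad u(y)=\sum_i\log|1-\rho\beta_ie(y)|.
\]
The function $u$ has mean zero, and
\[
\int|u''|\le4\pi^2\sum_i\int\frac{dy}{|1-\rho\beta_ie(y)|^2}\le\frac{4\pi^2n}{1-\rho^2}\le\frac{4\pi^2n^2}\lambda.
\]

Let $K=\lceil n/\lambda\rceil$ and $J_i=[i/K,(i+1)/K)$ for $i\in\Z/K\Z$. Set $b_i=1+\lceil K^{-1}\int_{J_i}|u''|\rceil$, so that $\sum_ib_i\ll n$. Let $u_0$ be the continuous function that is linear on each $J_i$ and takes the value $n_i=\lfloor u(i/K)\rfloor$ at $i/K$. Taylor's formula gives
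\[
|u-u_0|\le b_i\ \text{ on }J_i,\qquad|n_{i+1}-2n_i+n_{i-1}|\le b_{i-1}+b_i.
\]
Define $u_1=u_0+b_i$ on $J_i$. Then $u\le u_1$ and $\int u_1\le2K^{-1}\sum_ib_i\ll\lambda$, so $v=u_1-\int u_1$ has the required property.

The function $v$ is determined by the $b_i$ and the second differences of the periodic sequence $(n_i)$. These are $2K$ integers whose absolute values sum to $O(n)$. The number of possibilities is at most $2^{2K}\binom{O(n)+2K}{2K}=\exp(O(K\log\lambda))$.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $L$ be a number field of degree $r$, and let $n\ge100$. For each embedding $\sigma\colon L\to\mathbf C$, let $w_\sigma$ be a bounded measurable real function on $\R/\Z$, and suppose that $\sum_\sigma\int w_\sigma=0$. Put
\[
\norm Q_w^2=\sum_\sigma\int|Q^\sigma(e(y))|^2e^{-2w_\sigma(y)}\,dy.
\]
Then the number of $Q\in\CO_L[T]$ with $\deg Q\le n$ and $\norm Q_w^2\le X$ is $\ll n^X$, with an absolute implied constant.
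\end{lemma}

\begin{proof}
Let $V_j$ be the space of polynomials of degree at most $j$ over $L\otimes\R$, with the Euclidean norm $\norm\cdot_w$. Let $\pi_j$ be the orthogonal projection of $V_n$ onto the orthogonal complement of $V_{j-1}$ in $V_j$. Then $\Gamma_j=\pi_j(\CO_LT^j)$ is a lattice of rank $r$. A nonzero $Q\in\Gamma_j$ has a nonzero leading coefficient $\gamma\in\CO_L$. By Jensen's inequality and the inequality of arithmetic and geometric means,
\[
\norm Q_w^2\ge\sum_\sigma M(Q^\sigma)^2e^{-2\int w_\sigma}\ge r\,|N_{L/\Q}\gamma|^{2/r}\ge r.
\]
Comparing volumes, $\Gamma_j$ has at most $(2i+3)^r$ points of norm at most $(i+1)\sqrt r$. Therefore
\[
\sum_{Q\in\Gamma_j}n^{-\norm Q_w^2}\le1+\sum_{i\ge1}\big((2i+3)n^{-i^2}\big)^r=1+O(1/n).
\]
By Poisson summation, the sum over any translate of $\Gamma_j$ within its span is no larger.

Now $\norm Q_w^2=\sum_j\norm{\pi_jQ}_w^2$, and $\pi_jQ$ depends only on the coefficients of $T^j,\dots,T^n$. As the coefficient of $T^j$ runs over $\CO_L$, the vector $\pi_jQ$ runs over a translate of $\Gamma_j$. Summing over the coefficients in turn, starting with the constant term, we obtain $\sum_Qn^{-\norm Q_w^2}\le(1+O(1/n))^{n+1}\ll1$. The lemma follows.
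\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Take $\lambda=\sqrt\ell$. To each $Q$, attach the functions $v_\sigma\in\mathcal V$ that Lemma~\ref{lem:majorant} gives for the $Q^\sigma$, and the integers $h_\sigma=\lceil\log M(Q^\sigma)\rceil\in[0,r\ell]$. There are $\exp(O(rn\ell^{-1/3}))$ possibilities for these data. Fix them, let $\bar h$ be the average of the $h_\sigma$, and put $w_\sigma=v_\sigma+h_\sigma-\bar h$. Since $\bar h\le1+(1-\alpha)\ell/2$, we have
\[
\norm Q_w^2\le r\exp\big(2\bar h+O(\lambda)\big)\le m^{1-\alpha/2}.
\]
By Lemma~\ref{lem:gauss}, there are $\exp(O(m^{1-\alpha/2}\ell))$ choices of $Q$ with the given data. As $n\ge m/\ell^{10}$, this proves the proposition.
\end{proof}

\section{Factors and subfields}\label{sec:factors}

The next lemma is due in essence to Konyagin \cite{Kon99}; versions of it appear in \cite{BV,BKK,HK,Kogler}.

\begin{lemma}\label{lem:lacunary}
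Let $z\neq0$ be an algebraic integer of degree at most $2m$ that is not a root of unity. There is a prime $q\in(\ell^4,2\ell^4]$ such that $E(z^q)\ne0$ for all nonzero $E\in\Z[T]$ with $\norm E_2\le m^2$.
\end{lemma}

\begin{proof}
By \cite[Lemma~3]{Dobrowolski}, at most $\log(2m)/\log2$ primes $q$ satisfy $\deg z^q<\deg z$. Choose any other prime in the interval, so that $M(z^q)=M(z)^q$. Dobrowolski's theorem \cite{Dobrowolski} gives $\log M(z)\gg(\log\ell/\ell)^3$. Hence $M(z^q)>m^2\ge M(E)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factors}]
(a) Fix a nonzero algebraic integer $z$ of degree $d\le2m$, and put $\tau=z+z^{-1}$. As $\tau$ has degree at least $d/2$, the equation $F(\tau)=0$ determines the $a_j$ with $j<d/2$ from the others. So
\begin{equation}\label{eq:degree}
\PP(F(\tau)=0)\le e^{-\epsilon d/2}.
\end{equation}
If $z$ is not a root of unity, take $q$ from Lemma~\ref{lem:lacunary}. The equation then also determines the $a_j$ with $q\mid j$ from the others. Indeed, the difference of two solutions would give a relation $E(z^q)=0$ with $0<\norm E_2\le2m\sqrt{2m}$. In this case,
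\begin{equation}\label{eq:lac}
\PP(F(\tau)=0)\le\exp(-\epsilon m/(2\ell^4)).
\end{equation}

Let $n_0=\lceil m/\ell^4\rceil$. Roots of unity of order greater than $m/4$ have degree greater than $n_0$. We sum over the possible minimal polynomials of $z$, using Proposition~\ref{prop:count} with $L=\Q$. We apply \eqref{eq:lac} for $d\le n_0$ and \eqref{eq:degree} for $d>n_0$. The total is at most
\[
\exp\Big(\frac{n_0}{\ell^{1/4}}-\frac{\epsilon m}{2\ell^4}\Big)+\sum_{n_0<d\le2m}\exp\Big(\frac d{\ell^{1/4}}-\frac{\epsilon d}2\Big)\ll\exp\Big(-\frac{\epsilon m}{4\ell^4}\Big).
\]

(b) If $\ell^2<k\le m/4$, then \eqref{eq:degree} gives $\PP(\Phi_k\mid A)\le m^{-3}$. Let $k\le\ell^2$ and $\tau=2\cos(2\pi/k)$. We have $C_j(\tau)=2$ for $j\equiv0\bmod k$, and $C_j(\tau)=\tau$ for $j\equiv1\bmod k$. If $\tau$ is irrational, then given all other coefficients, the equation $B(\tau)=0$ prescribes the sum of the $a_j$, $1\le j<m$, over each of these two classes. By the Kolmogorov--Rogozin inequality, this has probability $\ll k/m$. For the five values of $k$ with $\tau$ rational, the first class alone gives the bound $O(m^{-1/2})$. Summing over $k$ completes the proof.
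\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subfields}]
Let $z$ be a zero of $A$, and let $L\subset\Q(z)$ have degree $r\in[2,\ell^{10}]$ and discriminant $d_L$. Then $|d_L|^{2m/r}\le|\Delta(A)|\le(2m^3)^{2m}$, so $|d_L|\le(2m^3)^r$. By Minkowski's theorem, as in the usual proof of Hermite's finiteness theorem, $L$ is generated by an algebraic integer whose conjugates have modulus at most $e^{O(r)}|d_L|^{1/2}$. This leaves $\exp(\ell^{O(1)})$ possibilities for $L$.

The minimal polynomial $Q$ of $z$ over $L$ has degree $2m/r$, and $A=\prod_\sigma Q^\sigma$. Since $r\ge2$, we have $\prod_\sigma M(Q^\sigma)=M(A)\le m^{r(1-\alpha)/2}$. By Proposition~\ref{prop:count}, each $L$ accounts for at most $\exp(2m/\ell^{1/4})$ polynomials $A$. Each of them occurs with probability at most $e^{-\epsilon m}$.
\end{proof}

\section{Fourier analysis modulo ideals}\label{sec:fourier}

In this section every $\mu_j$ is $\epsilon$-spread, with shift $d_j$. We write $N(I)$ for the index of an ideal $I\subset\Z[t]$.

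\begin{definition}
Let $p>2m$ be prime and let $U\in\F_p[t]$ be monic and irreducible. The maximal ideal $(p,U)$ is \emph{exceptional of order $k$} if $U(\zeta+\zeta^{-1})=0$ for some $\zeta\in\overline{\F}_p^\times$ of order $k\le m/4$. If there is no such $\zeta$, it is \emph{regular}. An ideal of finite index is \emph{regular} if all maximal ideals containing it are regular. In particular, they must all lie above primes greater than $2m$.
\end{definition}

Above a given $p$ there are at most $k$ exceptional ideals of order $k$, and so at most $m^2$ in all. If $B$ lies in one of order $k$, then $p$ divides $\Res(A,\Phi_k)$, and
\begin{equation}\label{eq:res}
|\Res(A,\Phi_k)|\le(3m^2)^k.
\end{equation}

We regard $\Z[T,T^{-1}]$ as a free module of rank $2$ over $\Z[t]$, with $t=T+T^{-1}$. If $I$ is regular, the ring $R_I=\Z[T,T^{-1}]/I\Z[T,T^{-1}]$ has $N(I)^2$ elements. The integers $1,\dots,2m$ and the elements $T^k-1$ with $1\le k\le m/4$ lie in none of its maximal ideals, so they are units. We let $T$ act on two-sided sequences by $(T\theta)_j=\theta_{j+1}$.

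\subsection*{Recurrent sequences}
The following lemma adapts Konyagin's method \cite{Kon92}, as developed in \cite{BV} and \cite{BBK}.

\begin{lemma}\label{lem:energy}
Let $\ell\le X\le m/\ell^6$, and let $I$ be regular with $N(I)\le e^X$. If $\theta\colon\Z\to\R/\Z$ is a nonzero sequence annihilated by $I$, then
\[
\sum_{1\le j\le m/2}\norm{\theta_j}^2\gg\frac m{X\ell^5}.
\]
\end{lemma}

\begin{proof}
Put $n=\lceil4X\rceil$ and $W=\lceil3n\ell^4\rceil$. It is enough to show that any $2W+1$ consecutive terms contribute at least $1/(16\ell)$. After a shift, suppose that this fails on $[0,2W]$. Let $x_j\in(-1/2,1/2]$ be the rational number representing $\theta_j$.

Let $q$ be either $1$ or a prime in $(\ell^4,2\ell^4]$. For a uniformly random $\omega\in\{\pm1\}^n$ and each $j\in[0,W]$, Hoeffding's inequality gives
\[
\PP\Big(\Big|\sum_{0\le i<n}\omega_ix_{j+qi}\Big|\ge\frac12\Big)\le\frac2{m^2}.
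\]
So for at least $2^{n-1}$ vectors $\omega$, all these sums are less than $1/2$ in absolute value. Since $2^{n-1}>N(I)^2$, two such vectors give the same element $\sum_i\omega_iT^{qi}$ of $R_I$. Write their difference as $2E_q(T^q)$, where $E_q\ne0$ has degree less than $n$ and coefficients in $\{0,\pm1\}$. For $0\le j\le W$, the number $(2E_q(T^q)x)_j$ is an integer of absolute value less than $1$. Since $2$ is a unit in $R_I$, we conclude that
\begin{equation}\label{eq:recurrence}
E_q(T^q)\theta=0\qquad\text{and}\qquad(E_q(T^q)x)_j=0\quad(0\le j\le W).
\end{equation}

Remove any power of $T$ from $E_1$ to get a polynomial $E$ whose first and last coefficients are $\pm1$. A sequence annihilated by $E$ is zero as soon as $n$ consecutive terms vanish. By \eqref{eq:recurrence}, there is a two-sided rational sequence $y$ with $Ey=0$ that agrees with $x$ on $[n,W]$. For each $q$, the sequence $E_q(T^q)y$ is annihilated by $E$ and vanishes on $[n,2n)$, so it is zero.

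Let $D$ be the monic generator of the annihilator of $y$ in $\Q[T]$. It divides $E$ and every $E_q(T^q)$. By Lemma~\ref{lem:lacunary}, all its zeros are roots of unity. They have degree less than $n$, hence order at most $m/4$, so $D$ is a unit in $R_I$. But $D\theta$ is annihilated by $E$ and vanishes on $[n,2n)$. Thus $D\theta=0$, and so $\theta=0$, a contradiction.
\end{proof}

\subsection*{Approximate equidistribution}
With $w_a=\frac12\min\{\mu_j(a),\mu_j(a+d_j)\}$, we have
\begin{equation}\label{eq:coins}
\mu_j\ge\sum_aw_a(\delta_a+\delta_{a+d_j}),\qquad2\sum_aw_a\ge\epsilon,
\end{equation}
where $\delta_a$ is the point mass at $a$. Put $s=\lfloor1/\epsilon\rfloor!$ and $\kappa=2\epsilon/s^2$. Then
\[
|\hat\mu_j(x)|\le1-\epsilon+\epsilon|\cos\pi d_jx|\le\exp(-4\epsilon\norm{d_jx}^2)\le\exp(-2\kappa\norm{sx}^2).
\]
Let $\nu$ give mass $\kappa/(8\pi^2)$ to each of $\pm1$, and the remaining mass to $0$. Then $\hat\nu(x)\ge1-\kappa\norm x^2/2\ge\exp(-\kappa\norm x^2)$, and so
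\begin{equation}\label{eq:fourier}
|\hat\mu_j(x)|\le\exp(-\kappa\norm{sx}^2)\,\hat\nu(sx).
\end{equation}
We introduce the auxiliary polynomial $G=\xi_0+\sum_{j=1}^{m-1}\xi_jC_j$, where the $\xi_j$ are independent with law $\nu$. The factor $\PP(G\in I)$ in the next lemma is what allows us to sum over moduli as large as $\exp(m^{1-o(1)})$.

\begin{lemma}\label{lem:equi}
There is $c_0=c_0(\epsilon)>0$ such that the following holds with $\eta(X)=\exp(-c_0m/(X\ell^5))$. Let $\ell\le X\le m/\ell^6$, and let $I$ be regular with $N(I)\le e^X$. Then:
\begin{enumerate}
\item[(a)] $|\PP(B\in I)-1/N(I)|\le\eta(X)\,\PP(G\in I)$;
\item[(b)] $|\PP(B\in\mathfrak p\cap I)-\PP(B\in\mathfrak p)/N(I)|\le\eta(X)$ for every exceptional ideal $\mathfrak p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an additive map $\psi\colon\Z[t]\to\R/\Z$, put $\theta^\psi_j=s\psi(C_j)$. By independence and \eqref{eq:fourier},
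\begin{equation}\label{eq:char}
|\EE\,e(\psi(B))|\le\exp\Big(-\kappa\sum_{1\le j<m}\norm{\theta_j^\psi}^2\Big)\,\EE\,e(\psi(sG)),
\end{equation}
and the last expectation lies in $[0,1]$. Suppose that $\psi\ne0$ vanishes on $I$. Since $tC_j=C_{j+1}+C_{j-1}$, the sequence $\theta^\psi$ is annihilated by $I$. It is nonzero, because $2s$ is invertible modulo $I$.

For (a), write $\PP(B\in I)$ as the average of $\EE\,e(\psi(B))$ over the characters $\psi$ of $\Z[t]/I$. The zero character contributes $1/N(I)$. Bound the others by \eqref{eq:char} and Lemma~\ref{lem:energy}, and note that the average of $\EE\,e(\psi(sG))$ is $\PP(sG\in I)=\PP(G\in I)$.

For (b), the characters of $\Z[t]/(\mathfrak p\cap I)$ are the sums $\phi+\psi$, where $\phi$ vanishes on $\mathfrak p$ and $\psi$ vanishes on $I$. Those with $\psi=0$ contribute $\PP(B\in\mathfrak p)/N(I)$. If $\mathfrak p$ has order $k$, then $\theta^\phi$ has period $k$. Hence $(T^k-1)\theta^{\phi+\psi}=(T^k-1)\theta^\psi$. For $\psi\ne0$ this sequence is nonzero and annihilated by $I$, so
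\[
4\sum_{1\le j<m}\norm{\theta_j^{\phi+\psi}}^2\ge\sum_{1\le j\le m/2}\norm{((T^k-1)\theta^\psi)_j}^2\gg\frac m{X\ell^5}.
\]
Now apply \eqref{eq:char} to $\phi+\psi$.
\end{proof}

We pass from equidistribution to independence by Brun's pure sieve, in the following standard form. From now on, $h=\lceil50\ell\rceil$.

\begin{lemma}\label{lem:sieve}
Let $\mathcal J$ be a finite set of pairwise coprime ideals of finite index, with $\sum_{I\in\mathcal J}1/N(I)\le3\ell$. For $S\subset\mathcal J$, let $I_S$ be the intersection of its members. Let $\mathcal X^*$ be a random subset of $\mathcal J$ containing each $I$ independently with probability $1/N(I)$. The total variation distance between $\{I\in\mathcal J:B\in I\}$ and $\mathcal X^*$ is
\[
\ll m^{-10}+2^h\sum_{|S|\le h}\Big|\PP(B\in I_S)-\frac1{N(I_S)}\Big|.
\]
\end{lemma}

\begin{proof}
For any random subset $\mathcal X$ of $\mathcal J$ and any $S_0$ with $|S_0|<h$, the Bonferroni inequalities give
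\[
\Big|\PP(\mathcal X=S_0)-\sum_{\substack{S\supset S_0\\|S|<h}}(-1)^{|S\setminus S_0|}\PP(S\subset\mathcal X)\Big|\le\sum_{\substack{S\supset S_0\\|S|=h}}\PP(S\subset\mathcal X).
\]
Also $\PP(|\mathcal X|\ge h)\le\sum_{|S|=h}\PP(S\subset\mathcal X)$. Apply these bounds to both random sets and sum over $S_0$, noting that each $S$ has at most $2^h$ subsets. The lemma follows because $\PP(S\subset\mathcal X^*)=1/N(I_S)$ and $2^h\sum_{|S|=h}1/N(I_S)\le(6\ell)^h/h!\le m^{-10}$.
\end{proof}

\section{Anatomy and long cycles}\label{sec:anatomy}

\begin{proof}[Proof of Proposition~\ref{prop:cycles}]
Let $\mathcal P$ be the set of primes in $(m^{10},2m^{10}]$. For $p\in\mathcal P$, let $\mathcal J_p$ be the set of regular maximal ideals $(p,U)$ with $\deg U\le m/\ell^{10}$. There are at most $p^d/d$ monic irreducibles of degree $d$, so $\sum_{I\in\mathcal J_p}1/N(I)\le\ell$. Let $\mathcal E_p$ be the event that $B$ lies in exactly one ideal $(p,U)\in\mathcal J_p$, and that this $U$ is linear. In the independent model, the corresponding event has probability
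\[
\pi_p\ge\frac{p-m^2}p\prod_{I\in\mathcal J_p}\Big(1-\frac1{N(I)}\Big)\gg\frac1m.
\]

We apply Lemma~\ref{lem:sieve} to $\mathcal J_p\cup\mathcal J_{p'}$, for distinct $p,p'\in\mathcal P$. Put $X=600m/\ell^8$. There are at most $e^X$ sets $S$ with $|S|\le h$, and each has $N(I_S)\le e^X$. A nonzero $G$ has leading coefficient $\pm1$, so it lies in at most $2m$ of our maximal ideals. Also $\PP(G=0)\le e^{-cm}$. By Lemma~\ref{lem:equi}(a),
\[
2^h\sum_{|S|\le h}\Big|\PP(B\in I_S)-\frac1{N(I_S)}\Big|\le2^h\eta(X)\big((2m+1)^h+e^{X-cm}\big)\le\exp\big(O(\ell^2)-c\ell^3\big).
\]
Hence $\PP(\mathcal E_p)=\pi_p+O(m^{-10})$ and $\PP(\mathcal E_p\cap\mathcal E_{p'})=\pi_p\pi_{p'}+O(m^{-10})$.

Let $Z$ be the number of events $\mathcal E_p$ that occur, and let $Z_0=\sum_p\pi_p\gg|\mathcal P|/m$. Then $\EE(Z-Z_0)^2\ll|\mathcal P|+|\mathcal P|^2m^{-10}$. By Chebyshev's inequality, $Z\ge Z_0/2\ge m^8$ with probability $1-O(1/m)$.

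If $A$ is irreducible, the integer $\Delta(B)\prod_{k\le m/4}\Res(A,\Phi_k)$ is nonzero. By \eqref{eq:disc}, \eqref{eq:res} and Mahler's bound, it has $O(m^2\ell)$ prime factors. So when $Z\ge m^8$, some $\mathcal E_p$ occurs with $p$ not among them. Modulo this $p$, the polynomial $B$ is squarefree and has no exceptional factor. It therefore has one linear factor, and its other irreducible factors have degree greater than $m/\ell^{10}$. A Frobenius element at $p$ has the required cycle type.
\end{proof}

\section{Interlude: interpolation and multiple roots}\label{sec:interpolation}

Only \eqref{eq:standing} is assumed in this section. Put $k=\lceil\ell^3\rceil$.

\begin{lemma}\label{lem:interpolation}
Let $\CO$ be either $\Z$ or $\F_p$ with $p>m$, and let $F\in\CO[t]$ be monic of degree $m$. There is a nonzero $\Lambda\in\CO[t,Y]$ of total degree at most $m^2$ with the following property. If $K$ is the quotient of $\CO$ by a maximal ideal, and $y\in K[t]$ satisfies
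\begin{equation}\label{eq:manyroots}
\deg y<k\qquad\text{and}\qquad\deg\gcd(F-y,F'-y')>4\sqrt m\,\ell^3,
\end{equation}
then $\Lambda(t,y)=0$ in $K[t]$. If $\CO=\Z$ and the coefficients of $F$ have size $\exp(O(m))$, then those of $\Lambda$ may be taken of size $\exp(m^{O(1)})$.
\end{lemma}

\begin{proof}
For $\Psi\in\CO[t,Y,Z]$ and a polynomial $y$, write $\Psi[y]=\Psi(t,y,y')$. Let $n=\lceil3\sqrt m\rceil$. If $\Psi$ has total degree at most $n$, the condition $\Psi[F]=0$ consists of $mn+1$ linear equations in $\binom{n+3}3>mn+1$ unknowns. Choose a nonzero solution $\Psi$ of least total degree. By minimality, it is irreducible over the fraction field of $\CO$. It involves $Z$, since otherwise it would be divisible by $Y-F$, which has degree $m>n$. As the characteristic is zero or exceeds $n$, the partial derivative $S=\Psi_Z$ is nonzero. By minimality again, $S[F]\ne0$.

If $y$ satisfies \eqref{eq:manyroots}, then $\Psi[y]=\Psi[y]-\Psi[F]$ is divisible by $\gcd(F-y,F'-y')$. Its degree is at most $nk\le4\sqrt m\,\ell^3$. Hence $y$ solves the differential equation $\Psi[y]=0$.

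We now turn this into an algebraic equation. Consider the derivation
\[
\mathcal D=S\,(\partial_t+Z\partial_Y)-(\Psi_t+Z\Psi_Y)\,\partial_Z.
\]
Let $y$ be any solution of $\Psi[y]=0$, over $\CO$ or over $K$. Differentiating the equation shows that $(\mathcal D\Omega)[y]=S[y]\cdot(\Omega[y])'$ for every $\Omega\in\CO[t,Y,Z]$. Define
\[
\Omega_1=Z,\qquad\Omega_{j+1}=S\,\mathcal D\Omega_j-(2j-2)\,\Omega_j\,\mathcal DS.
\]
By induction, $\deg\Omega_j\le2nj$ and
\[
\Omega_j[y]=S[y]^{2j-2}\,y^{(j)}.
\]
In particular, $\Omega_k[y]=0$ for every solution of degree less than $k$. On the other hand, $F$ is a solution with $S[F]\ne0$ and $F^{(k)}\ne0$, so $\Omega_k[F]\ne0$. Thus $\Psi$ does not divide $\Omega_k$, and $\Lambda=\Res_Z(\Psi,\Omega_k)$ is nonzero. It has total degree at most $2n^2k\le m^2$. It lies in the ideal $(\Psi,\Omega_k)$ of $\CO[t,Y,Z]$, so $\Lambda(t,y)=0$ whenever \eqref{eq:manyroots} holds.

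Finally, let $\CO=\Z$. The linear system for $\Psi$ has $m^{O(1)}$ entries, each of size $\exp(m^{O(1)})$. Cramer's rule provides a solution of least degree with coefficients of size $\exp(m^{O(1)})$. Each of the $k$ steps of the recursion multiplies the size of the coefficients by at most $\exp(m^{O(1)})$, and the resultant is a determinant of order $m^{O(1)}$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:multiple}]
Condition on $a_k,\dots,a_{m-1}$, and write $B=F-y$ with $y=-a_0-\sum_{1\le j<k}a_jC_j$. Then $F$ is fixed, with coefficients of size $\exp(O(m))$. Call a prime $p>2m$ \emph{bad} for $y$ if \eqref{eq:manyroots} holds over $\F_p$. We first confine the bad primes to a short list that depends only on $F$.

Choose a prime $q\in(\ell^{3/2},2\ell^{3/2}]$. Let $\Pi\in\Z[t]$ be the minimal polynomial of $\tau=2\cos(2\pi/q)$, which is monic of degree $(q-1)/2$. Take $\Lambda$ from Lemma~\ref{lem:interpolation} with $\CO=\Z$, and divide it by the largest possible power of $\Pi$ to obtain $\Lambda_1\in\Z[t,Y]$. Then $\Lambda_1(\tau,Y)\ne0$, and the coefficients of $\Lambda_1$ still have size $\exp(m^{O(1)})$. If $p$ is bad for $y$, then $\Lambda_1(t,y)\equiv0\bmod p$, because $\Pi$ is monic. So $p$ divides the integer
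\[
n(y)=N_{\Q(\tau)/\Q}\,\Lambda_1(\tau,y(\tau)),
\]
which has size $\exp(m^{O(1)})$.

The value $y(\tau)$ determines the $a_j$ with $j<(q-1)/2$ from the others. Since $\Lambda_1(\tau,Y)$ has at most $m^2$ zeros,
\[
\PP(n(y)=0)\le m^2e^{-\epsilon(q-1)/2}\ll1/m.
\]
On the other hand, $y(\tau)$ depends only on $a_0$ and on the sums of the $a_j$, $1\le j<k$, over the residue classes modulo $q$. It therefore takes at most $(2km+1)^{q+1}=\exp(O(\ell^{5/2}))$ values. Let $\mathcal L$ be the set of primes $p>2m$ dividing some nonzero value of $n(y)$. Then $|\mathcal L|\le\exp(O(\ell^{5/2}))$, and every bad prime lies in $\mathcal L$ unless $n(y)=0$.

Now fix $p\in\mathcal L$ and apply Lemma~\ref{lem:interpolation} with $\CO=\F_p$. It shows that at most $m^2$ polynomials in $\F_p[t]$ satisfy \eqref{eq:manyroots}. As $p>2m$, each of them arises from at most one choice of $a_0,\dots,a_{k-1}$. Hence some prime in $\mathcal L$ is bad with probability at most $|\mathcal L|\,m^2e^{-\epsilon k}\ll1/m$.
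\end{proof}

\section{Ramification and reflections}\label{sec:ramification}

In this section we prove Proposition~\ref{prop:reflection}. Put $P=\exp(\sqrt m/\ell^{10})$. The letter $p$ denotes a prime in $(m^{10},P]$. The letters $a,a'$ denote integers in $[0,p)$ for which $(p,t-a)$ and $(p,t-a')$ are regular. We write $I_{p,a}=(p,(t-a)^2)$. With $X_1=2h\log P\ll\sqrt m/\ell^9$, we have
\begin{equation}\label{eq:eta1}
\eta(X_1)\le e^{-\sqrt m}.
\end{equation}

\begin{lemma}\label{lem:exists}
With probability $1-O(\ell^{11}/\sqrt m)$, the polynomial $B$ lies in some $I_{p,a}$.
\end{lemma}

\begin{proof}
The ideals $I_{p,a}$ are pairwise coprime. By Mertens' theorem,
\[
\sum_{p,a}\frac1{N(I_{p,a})}=\sum_p\frac{p-O(m^2)}{p^2}=\log\frac{\log P}\ell+O(1).
\]
So in the independent model, no ideal is chosen with probability $\ll\ell/\log P=\ell^{11}/\sqrt m$. In Lemma~\ref{lem:sieve} there are at most $P^{2h}=e^{X_1}$ sets $S$, and each has $N(I_S)\le e^{X_1}$. By Lemma~\ref{lem:equi}(a) and \eqref{eq:eta1}, the total variation distance is $O(m^{-10})$.
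\end{proof}

\begin{lemma}\label{lem:simple}
With probability $1-O(\ell/\sqrt m)$, none of the following happens for any $p$:
\begin{enumerate}
\item[(a)] $B$ lies in $(p,(t-a)^3)$, in $(p,t-a)^2$, or in $I_{p,a}\cap I_{p,a'}$, for some $a\ne a'$;
\item[(b)] $B$ lies both in some $I_{p,a}$ and in an exceptional ideal above $p$;
\item[(c)] $B\in(p,U^2)$ for some regular maximal ideal $(p,U)$ with $\deg U\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) These ideals have indices $p^3$, $p^3$ and $p^4$. By Lemma~\ref{lem:equi}(a), the total probability is $\ll\sum_pp^{-2}+P^3\eta(X_1)\ll m^{-10}$.

(b) By Lemma~\ref{lem:equi}(b), the probability is at most
\[
P^2m^2\eta(X_1)+\sum_{k\le m/4}\EE\sum_p\frac1p\,\#\{\mathfrak p\text{ exceptional of order $k$ above }p:B\in\mathfrak p\}.
\]
The sum over $p$ is always at most $k\ell$. If $\Phi_k\nmid A$, then by \eqref{eq:res} at most $k$ primes contribute, and the sum is at most $k^2m^{-10}$. Proposition~\ref{prop:factors}(b) now gives the bound $O(\ell/\sqrt m)$.

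(c) By Proposition~\ref{prop:multiple}, we may assume that $\deg U\le4\sqrt m\,\ell^3$. Put $X_2=8m/\ell^7$. There are at most $e^{X_2}$ such pairs $(p,U)$, and each has $N((p,U^2))\le e^{X_2}$. Let $Z$ be the number of them with $G\in(p,U^2)$. By Lemma~\ref{lem:equi}(a), the probability is at most
\[
\sum_p\sum_{d\ge2}p^{-d}+\eta(X_2)\,\EE Z\ll m^{-10}+e^{-c\ell^2}\,\EE Z.
\]
It remains to show that $\EE Z\ll m^3$.

Apply Proposition~\ref{prop:factors}(a) to $G$, with all laws equal to $\nu$ and with $\alpha=1/3$. The exceptional event, together with the event $G=0$, contributes $\ll\exp(X_2-cm/\ell^4)\ll1$ to $\EE Z$. Suppose that neither occurs. The polynomial $T^{\deg G}G(T+T^{-1})$ has coefficients in $\{0,\pm1\}$. So its zeros satisfy $1/2\le|z|\le2$, and its multiple zeros satisfy $M(z)\le(2m)^{1/4}\le m^{1/3}$. The multiple zeros are therefore roots of unity of order at most $m/4$.

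Write $G=\pm G_1G_2$, where $G_2$ is the product of the monic irreducible factors that occur exactly once. By the above, $G_1$ lies in no regular maximal ideal. So $G\in(p,U^2)$ implies that $p\mid\Delta(G_2)$. The zeros of $G_2$ have modulus at most $5/2$, whence $0<|\Delta(G_2)|\le5^{m^2}$. This leaves at most $m^2$ primes $p$, and at most $m$ choices of $U$ for each. Thus $Z\le m^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reflection}]
The ideals $(p,t\pm2)$ are exceptional. So by Lemmas~\ref{lem:exists} and~\ref{lem:simple}, with the required probability there are $p$ and $a$ such that
\[
B\equiv(t-a)^2V\bmod p,\qquad p^2\nmid B(a),\qquad p\nmid B(2)B(-2),
\]
where $V\in\F_p[t]$ is squarefree and $V(a)\neq0$. By Hensel's lemma, $B$ has a quadratic factor over $\Z_p$ that is Eisenstein in the variable $t-a$. Hence some element $g$ of an inertia group at $p$ exchanges its two zeros $\beta_1,\beta_2$.

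The element $g$ preserves the residue of each zero of $B$ and of $A$ in $\overline\F_p$. It therefore fixes the other zeros of $B$. For each zero $\beta$ of $B$, the two zeros of $T^2-\beta T+1$ have different residues, because $\beta\not\equiv\pm2$. So $g$ fixes the zeros of $A$ lying over any $\beta\ne\beta_1,\beta_2$. It exchanges each zero over $\beta_1$ with the zero over $\beta_2$ that has the same residue. Thus $g$ is a reflection.
\end{proof}

\section{The discriminant}\label{sec:disc}

As in \cite{Hokken,HK}, we separate the coefficients of even and odd index. The count at the end does not depend on the position of the two intervals involved, and so the bound does not depend on the size of the coefficients.

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
By \eqref{eq:disc}, it is enough to bound the probability that $B(2)B(-2)$ is a nonzero square. By \eqref{eq:coins}, we may write $a_j=b_j+e_j\omega_j$. Here the pairs $(b_j,e_j)$ are independent, $e_j\in\{0,d_j\}$ is nonzero with probability at least $\epsilon$, and the $\omega_j$ are further independent uniform elements of $\{0,1\}$. With probability $1-O(1/m)$, at least $\epsilon m/4$ indices of each parity have $e_j\ne0$. Condition on pairs $(b_j,e_j)$ for which this holds.

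We have $B(\pm2)=X_0\pm X_1$, where $X_0$ and $X_1$ collect the terms of even and odd index. These two variables are independent. By the Kolmogorov--Rogozin inequality, each value of the pair $(B(2),B(-2))$ has probability $\ll1/m$. By Hoeffding's inequality, with probability $1-O(1/m)$ the pair lies in a fixed product $J_1\times J_2$ of intervals of length $W\asymp\sqrt{m\ell}$.

For a squarefree integer $n$ of either sign, let $r_i(n)$ be the number of elements of $J_i$ of the form $nx^2$ with $x\ge1$. The number of points of $J_1\times J_2$ whose coordinates multiply to a nonzero square is
\[
\sum_nr_1(n)r_2(n)\le\frac12\sum_n\big(r_1(n)^2+r_2(n)^2\big).
\]
Two elements $nx^2$ and $ny^2$ of $J_i$, with $x>y$, are determined by the sign of $n$ and the triple $(|n|,x-y,x+y)$. The product of this triple is at most $W$. Hence $\sum_nr_i(n)^2\ll W(\log W)^2$, and the probability in question is $\ll W\ell^2/m\ll\ell^{5/2}/\sqrt m$.
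\end{proof}

\end{document}
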